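# Schauder exponents of optimal order and rectifiable branch sets for Q-valued elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen both main theorems of Luchese (arXiv:2609.12950). First, the $Q$-valued Schauder estimates hold for every exponent $\alpha<c(n)/Q$, with $c(n)$ explicit and independent of the codimension. The order $1/Q$ is optimal. Second, the branch set of a stationary $C^{1,\alpha}$ $Q$-valued graph is countably $(n-2)$-rectifiable, and its top-multiplicity part has locally finite Minkowski content. This holds in any smooth ambient metric and for all smooth elliptic systems in divergence form with scalar principal symbol. In particular, branch sets have zero 2-capacity, as had been conjectured.

## 1. Introduction

Let $u=\sum_\ell[\![u_\ell]\!]:\Omega\subset\mathbb R^n\to\mathcal A_Q(\mathbb R^k)$ be $C^1$, with first jet $j_1u=\sum_\ell[\![(u_\ell,Du_\ell)]\!]$. Let $\bar u$ be the average of the sheets, and put
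$$w=\sum_\ell[\![u_\ell-\bar u]\!],\qquad K_u=\{|w|=|Dw|=0\}.$$
The *branch set* $\mathcal B_u$ consists of the points near which $u$ is not a sum of single-valued $C^1$ maps.

### Previous results

**Schauder estimates.** For $Q$-valued solutions of small quasilinear perturbations of $\Delta u=f$, Luchese [L1, Theorems 4.5 and 4.10] proved the a priori estimates
$$\begin{aligned}\|u\|_{C^{1,\alpha}(B_{1/2})}&\le C(\|u\|_{L^2(B_1)}+\|f\|_{L^\infty(B_1)}),\\ \|u\|_{C^{2,\alpha}(B_{1/2})}&\le C(\|u\|_{L^2(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}).\end{aligned}\tag{1.1}$$
They hold for $\alpha<\delta(n,k,Q)$ and $\alpha<\delta(n,kn,Q)$ respectively. Here $\delta(n,k,Q)\le1$ is any *homogeneity gap* that is nonincreasing in $Q$. This means that no nonzero Dirichlet-stationary map in $W^{2,2}_{\rm loc}(\mathbb R^n,\mathcal A_Q(\mathbb R^k))$ is homogeneous of a degree in $(1,1+\delta)$.

The optimal gap is $1/Q$ when $n=2$ [L1] or $Q=2$ [SW, St]. For $n\ge3$, [L1] obtains an unspecified gap by contradiction; see also [L2]. Stanbury [St] showed that the differentials of these maps are Dirichlet minimising, so Almgren's Hölder exponent is a gap. He records the optimal exponent for $n,Q\ge3$ as open. To my knowledge, its order in $Q$ was also unknown.

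**Branch sets.** For stationary $C^{1,\alpha}$ graphs, [L1, Theorem 5.7] gives $\dim_{\mathcal H}\mathcal B_u\le n-2$, using the stratification theory of Krummel, Minter and Wickramasekera [KMW]. Rectifiability was known for $Q=2$, by Krummel and Wickramasekera [KW]. For the Laplace equation, rectifiability and a Minkowski bound for $K_u$ follow from [St] and [DMSV]. For stationary graphs of general multiplicity, even the vanishing of the 2-capacity of $\mathcal B_u$ in codimension one is left as a conjecture in [L2].

### New results

Set
$$\delta_3(Q)=\frac3{4Q+6},\qquad \delta_n(Q)=\frac1{(n-1)^{n-3}Q+1}\quad(n\ge4).$$

**Theorem A.** *Let $n\ge3$. If $v\in W^{2,2}_{\rm loc}(\mathbb R^n,\mathcal A_Q(\mathbb R^k))$ is nonzero, Dirichlet-stationary and homogeneous of degree $1+\sigma>1$, then $\sigma\ge\delta_n(Q)$.*

*Consequently, both estimates (1.1) hold for every $k$ and all $0<\alpha<\delta_n(Q)$, with the other hypotheses of [L1] unchanged. So do the Liouville and Bernstein theorems [L1, Theorem 3.17 and Corollary 5.2].*

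The function $\operatorname{Re}z^{1+1/Q}$, where $z=x_1+ix_2$, shows that no gap exceeds $1/Q$. The first estimate in (1.1) itself fails for $1/Q<\alpha\le1/2$. Indeed, the harmonic functions
$$\sum_{\zeta^Q+t\zeta=z}\Big[\!\!\Big[\operatorname{Re}\Big(\tfrac Q{Q+1}\zeta^{Q+1}+\tfrac t2\zeta^2\Big)\Big]\!\!\Big]$$
are $C^{1,1/2}$ for $t\ne0$. They stay bounded as $t\to0$, while their gradients $\bar\zeta$ converge to $\bar z^{1/Q}$. So the order in $Q$ in Theorem A is optimal in every dimension.

For the second theorem, consider a system with smooth coefficients,
$$\operatorname{div}\mathscr A(x,u,Du)+\mathscr B(x,u,Du)=0.\tag{1.2}$$
As in [L1], $u$ is a *weak solution* if, for all $\Psi\in C^1_c(\Omega\times\mathbb R^k,\mathbb R^k)$,
$$\int\sum_\ell\Big(\mathscr A(x,u_\ell,Du_\ell):D[\Psi(x,u_\ell)]-\mathscr B(x,u_\ell,Du_\ell)\cdot\Psi(x,u_\ell)\Big)=0.$$
We assume that the principal symbol is scalar up to an invertible factor:
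$$\sum_{i,j}\frac{\partial\mathscr A^i_\kappa}{\partial P^\lambda_j}\xi_i\xi_j=M_{\kappa\lambda}\sum_{i,j}a^{ij}\xi_i\xi_j.\tag{S}$$
Here $M$ is invertible, $a$ is symmetric and positive definite, and both are smooth in $(x,y,P)$.

Every scalar elliptic equation satisfies (S). So does the minimal surface system of any smooth Riemannian metric on $\Omega\times\mathbb R^k$. To see this, let $F$ be the area integrand and $g$ the induced metric. The second derivative of $F$ in the direction $\eta\otimes\xi$ is $F\,|(0,\eta)^\perp|^2|\xi|_g^2$. Graphs that are stationary as varifolds are weak solutions of this system.

**Theorem B.** *Let $n\ge2$, let $\Omega$ be connected, and let $u\in C^{1,\alpha}_{\rm loc}(\Omega,\mathcal A_Q(\mathbb R^k))$, $\alpha>0$, be a weak solution of a system (1.2) satisfying (S). Then $u\in W^{2,2}_{\rm loc}$, and the following hold.*

1. *Suppose $K_u\neq\Omega$. Then $w$ vanishes to infinite order nowhere, and $K_u$ is countably $(n-2)$-rectifiable. Moreover, every compact $F\subset K_u$ satisfies*
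$$|\{\operatorname{dist}(\cdot,F)<r\}|\le C(u,F)\,r^2\qquad(0<r\le1).$$
2. *The set $\mathcal B_u$ is countably $(n-2)$-rectifiable, has $\sigma$-finite $\mathcal H^{n-2}$ measure, and has zero Sobolev 2-capacity. If $Q=2$, its $\mathcal H^{n-2}$ measure is locally finite.*

This proves the capacity conjecture of [L2], in every codimension. Luchese [L2] reduced a compactness question of Bellettini [Be] to that conjecture. His conditional theorem therefore becomes unconditional: two-sided stable minimal immersed hypersurfaces whose singular sets have vanishing relative 2-capacity form a compact class under locally uniform mass bounds.

We do not decide whether the gap is exactly $1/Q$, nor whether all of $\mathcal B_u$ has locally finite measure when $Q\ge3$.

### Methods

Theorem A uses the target stress of [L1]. We project it to 2-planes and apply Serre's determinant inequality [Se]. A similar projection method appears in work of Almgren and of De Philippis and Pigati [DP] on Michael–Simon inequalities. We combine this with the isoperimetric inequality for the level sets of the projected gradient. The two are linked by a null Lagrangian, a tool also used in [St].

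Theorem B uses neither the $Q$-valued Schauder estimates nor [KMW]. Its main step is strong unique continuation. There we alternate a Carleman estimate with approximation of $\bar u$ by classical solutions, in place of Almgren's center manifold. We conclude with a frequency function and the method of Naber and Valtorta [NV], as adapted to frequency in [DMSV].

## 2. Conventions and quoted results

As in [L1], $f\in W^{2,2}$ means that $f$ and $j_1f$ belong to $W^{1,2}$. Sheets are labelled measurably, and expressions such as $|Df|^2$ or $f\cdot\Delta f$ are summed over sheets. Integration by parts means the divergence theorem for a single-valued field $\sum_\ell X(x,f_\ell,Df_\ell)$, together with the chain rule [DS1].

**(F1)** [L1, Lemma 3.9] If $\sum_\ell[\![(f_\ell,g_\ell)]\!]\in W^{1,2}_{\rm loc}$ and $g$ has compact support, then $\int D_if\cdot D_jg=\int D_jf\cdot D_ig$.

**(F2)** [L1, Lemma 3.10, Theorem 3.11] If $f\in W^{2,2}_{\rm loc}$, then each $D^2f_\ell$ is symmetric a.e. If $f$ is also stationary for outer variations of the Dirichlet energy, then $\Delta f_\ell=0$ a.e. and $Df$ is Dirichlet-stationary. In particular, $|Df|^2$ is then subharmonic.

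**(F3)** [L1, §2.2, Lemma 4.3] The first jet of a $C^{1,\alpha}$ map is locally $C^{0,\alpha}$. Near a point outside $K_u$, a $C^{1,\alpha}$ weak solution is a sum of $C^{1,\alpha}$ weak solutions of smaller multiplicities.

**(F4)** [L1, Lemma 2.10] A bounded sequence in $W^{2,2}$ of a ball has a subsequence whose first jets converge in $L^2$ to the first jet of a $W^{2,2}$ map.

For $n\ge3$ and a measure $\mu$, set
$$\beta_\mu(x,r)^2=r^{-n}\inf_V\int_{B_r(x)}\operatorname{dist}(y,V)^2\,d\mu(y),$$
where $V$ ranges over affine $(n-2)$-planes.

**(F5)** [NV, Theorem 3.4] There are $\varepsilon_0(n),C_0(n)>0$ with the following property. Let $B_{s_i}(x_i)$ be disjoint balls with $x_i\in B_t(y)$ and $s_i\le t$, and let $\mu=\sum s_i^{n-2}\delta_{x_i}$. If
$$\int_{B_r(z)}\int_0^r\beta_\mu(x,s)^2\frac{ds}s\,d\mu(x)\le\varepsilon_0r^{n-2}$$
for all $z$ and all $r\le2t$, then $\sum s_i^{n-2}\le C_0t^{n-2}$.

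**(F6)** [AT] Let $\mu$ be the restriction of $\mathcal H^{n-2}$ to a compact set of finite measure. If $\int_0^1\beta_\mu(x,r)^2\,dr/r<\infty$ for $\mu$-a.e. $x$, then the set is countably $(n-2)$-rectifiable.

## 3. Proof of Theorem A

Write $S=S^{n-1}$, let $\nabla$ be the tangential gradient, and put $s=\mathcal H^{n-3}(S^{n-3})$. Then $|S|=2\pi s/(n-2)$.

Let $G:\mathbb R^n\to\mathcal A_Q(\mathbb R^n)$ be the gradient of a nonzero component of $v$. It is homogeneous of degree $\sigma$, and it is locally bounded by (F2). Set
$$H=\int_S|G|^2>0,\qquad\lambda=\sigma(\sigma+n-2).$$
Test outer stationarity with $\eta(|x|)\Psi(|x|^{-\sigma}Y)$, where $\eta\in C_c^\infty(0,\infty)$, and integrate in the radius. This gives
$$\int_S\nabla G:\nabla[\Psi(G)]=\lambda\int_SG\cdot\Psi(G)\qquad\text{for all }\Psi\in C^1(\mathbb R^n,\mathbb R^n).\tag{3.1}$$

At a.e. $x\in S$, the matrix $A=DG_\ell$ is symmetric and trace-free, $Ax=\sigma G_\ell$, and $\nabla G_\ell=A(I-x\otimes x)$. Hence
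$$\sum_{i<j}\langle\nabla G^i_\ell\wedge\nabla G^j_\ell,e_i\wedge e_j\rangle=\tfrac12\big[(\operatorname{tr}\nabla G_\ell)^2-\operatorname{tr}((\nabla G_\ell)^2)\big]=\tfrac12\big(\sigma^2|G_\ell|^2-|\nabla G_\ell|^2\big).$$
Since $\int_S|\nabla G|^2=\lambda H$ by (3.1), it follows that
$$\sum_{i<j}\int_S\sum_\ell\langle\nabla G^i_\ell\wedge\nabla G^j_\ell,e_i\wedge e_j\rangle=-\frac{(n-2)\sigma}2H.\tag{3.2}$$

**Lemma 3.1.** *For $g\in W^{1,2}(S,\mathcal A_Q(\mathbb R^2))$ there is a nonnegative $m_g\in L^1(\mathbb R^2)$ such that*
$$\int\varphi\,m_g=\int_S\sum_\ell\varphi(g_\ell)\,|\nabla g_\ell^1\wedge\nabla g^2_\ell|\qquad\text{for all }\varphi\in C_b(\mathbb R^2).$$
*If $n=3$, then $m_g$ is an even integer a.e. If $n\ge4$ and $\theta=1/(n-3)$, then for $i<j$,*
$$\Big|\int_S\sum_\ell\langle\nabla g^1_\ell\wedge\nabla g^2_\ell,e_i\wedge e_j\rangle\Big|\le\int m_g\min\{1,(m_g/s)^\theta\}.\tag{3.3}$$

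*Proof.* Suppose first that $g$ is Lipschitz. The coarea formula gives the first assertion, with
$$m_g(y)=\int_S\#\{\ell:g_\ell(x)=y\}\,d\mathcal H^{n-3}(x).$$
The graph of $g$ is an integral cycle in $S\times\mathbb R^2$ [DS2, Theorem 2.1]. For a.e. $y\in\mathbb R^2$, its slice over $y$ is therefore an integral $(n-3)$-cycle $T_y$ in $S$ of mass at most $m_g(y)$. For every smooth $(n-3)$-form $\omega$,
$$\int T_y(\omega)\,dy=\int_S\sum_\ell dg^1_\ell\wedge dg^2_\ell\wedge\omega.\tag{3.4}$$

If $n=3$, the projection of the graph to $\mathbb R^2$ is a compactly supported 2-cycle, hence zero. So $T_y$ is a sum of $m_g(y)$ signed Dirac masses whose signs add up to zero. Thus $m_g(y)$ is even.

If $n\ge4$, take $\omega=\iota_x{*}(dx_i\wedge dx_j)$. Contracting $\nabla g^1_\ell\wedge\nabla g^2_\ell\wedge{*}(dx_i\wedge dx_j)$ with $x$ shows that the right side of (3.4) is the integral on the left of (3.3). Since $|\omega|\le1$ on $S$, we have $|T_y(\omega)|\le m_g(y)$.

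The form $\omega$ is pulled back from the space $\mathbb R^{n-2}$ of the remaining coordinates, where $d\omega$ is $\pm(n-2)$ times the volume form. The projection of $T_y$ to $\mathbb R^{n-2}$ bounds a top-dimensional current. Its density $\phi$ is a compactly supported, *integer-valued* BV function with $|D\phi|(\mathbb R^{n-2})\le m_g(y)$. Integrality and the sharp Sobolev inequality give
$$|T_y(\omega)|\le(n-2)\int|\phi|\le(n-2)\int|\phi|^{1+\theta}\le s\,(m_g(y)/s)^{1+\theta}.$$
This proves (3.3).

For general $g$, Lipschitz truncation [DS1, Proposition 4.4] gives Lipschitz maps $g_h$ with
$$\int_{\{g_h\ne g\}}(|\nabla g_h|^2+|\nabla g|^2)\to0.$$
The measures $m_{g_h}dy$ then converge in total variation to the measure defining $m_g$. So $m_g$ exists and $m_{g_h}\to m_g$ in $L^1$. The integrand on the right of (3.3) is a Lipschitz function of $m_g$, so all assertions pass to the limit. ∎

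**Lemma 3.2.** *Let $g$ be the orthogonal projection of $G|_S$ to a 2-plane. Put $H_g=\int_S|g|^2$ and $t=\lambda Q/(n-2)$. Then*
$$\int m_g\le\frac{\lambda H_g}2,\qquad\frac1s\int m_g^2\le t\,\frac{\lambda H_g}2.$$

*Proof.* Identity (3.1) also holds for $g$. Thus $\int_S|\nabla g|^2=\lambda H_g$, which gives the first bound.

For a mollifier $\varphi\ge0$ on $\mathbb R^2$, put
$$\Sigma(y)=\int_S\sum_\ell\varphi(y-g_\ell)\,\nabla g_\ell(\nabla g_\ell)^T.$$
This is a smooth, compactly supported field of positive semidefinite $2\times2$ matrices. By (3.1),
$$\operatorname{div}\Sigma(y)=-\lambda\int_S\sum_\ell\varphi(y-g_\ell)g_\ell,\qquad\text{so}\qquad\|\operatorname{div}\Sigma\|_{L^1}^2\le\lambda^2Q|S|H_g.$$
The function $\sqrt{\det}$ is concave and 1-homogeneous on such matrices. Hence $\sqrt{\det\Sigma}\ge\varphi*m_g$.

Serre's inequality [Se] states that
$$Z:=\int\det\Sigma\le\frac1{4\pi}\|\operatorname{div}\Sigma\|_{L^1}^2.$$
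We recall its proof. If $Z>0$, let $\psi$ be a convex 1-Lipschitz Brenier potential transporting $Z^{-1}\det\Sigma\,dy$ to the uniform probability measure on the unit disc. Its Alexandrov Hessian satisfies $\det D^2\psi=\pi\det\Sigma/Z$ a.e. on $\{\det\Sigma>0\}$, and is dominated by its distributional Hessian. Therefore
$$\|\operatorname{div}\Sigma\|_{L^1}\ge\int\Sigma:D^2\psi\ge2\int\sqrt{\det\Sigma\,\det D^2\psi}\ge2\sqrt{\pi Z}.$$

Letting $\varphi$ tend to a Dirac mass, we obtain $\int m_g^2\le\lambda^2Q|S|H_g/(4\pi)=st\lambda H_g/2$. ∎

**Conclusion for $n\ge4$.** Since $0<\theta\le1$, Hölder's inequality and Lemma 3.2 give
$$\int m_g(m_g/s)^\theta\le t^\theta\lambda H_g/2.$$
Apply this and (3.3) to $g=(G^i,G^j)$, and sum over $i<j$. The numbers $H_g$ add up to $(n-1)H$, so (3.2) yields
$$(n-2)\sigma\le(n-1)\lambda t^\theta.$$
With $b=1+\sigma/(n-2)$, we have $\lambda=(n-2)\sigma b$ and $t=\sigma bQ$. Hence
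$$\sigma\,b^{\,n-2}\ge\frac1{(n-1)^{n-3}Q}.$$
We may assume $\sigma<1$. Then $b^{n-2}\le e^\sigma\le(1-\sigma)^{-1}$, and $\sigma\ge\delta_n(Q)$ follows.

**Conclusion for $n=3$.** Now $s=2$ and $m_g\le m_g^2/2$, so $\int m_g\le\lambda^2QH_g/2$. Average this over all 2-planes. The mean of $H_g$ is $2H/3$. The mean of $\int m_g$ is half of
$$\mathsf a=\int_S\sum_\ell|\partial_{\tau_1}G_\ell\times\partial_{\tau_2}G_\ell|,$$
where $\tau_1,\tau_2$ is an orthonormal tangent frame.

The sum over $i<j$ in (3.2) equals $\langle\partial_{\tau_1}G_\ell\wedge\partial_{\tau_2}G_\ell,\tau_1\wedge\tau_2\rangle$ on each sheet. Thus
$$\frac{\sigma H}2\le\mathsf a\le\frac23\lambda^2QH,\qquad\text{that is,}\qquad\sigma(1+\sigma)^2\ge\frac3{4Q}.$$
We may assume $\sigma<1/2$. Then $(1+\sigma)^2\le(1-2\sigma)^{-1}$, so $\sigma\ge\delta_3(Q)$.

Finally, $\delta_n(Q)$ is at most 1, decreasing in $Q$ and independent of $k$. It is therefore an admissible choice of $\delta(n,k,Q)$ throughout [L1]. This proves Theorem A. ∎

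## 4. Second derivatives

We turn to Theorem B, and assume without loss of generality that $\alpha<1$. Write
$$J_\ell=(u_\ell,Du_\ell),\qquad\bar J=j_1\bar u,\qquad\rho=|j_1w|,\qquad K=K_u=\{\rho=0\}.$$

**Normalisation at a point of $K$.** Move the point to $0$ and subtract the common tangent affine map, so that $J_\ell(0)=0$. Make a linear change of $x$ and multiply the system by a constant matrix, so that $a=I$ and $M=I$ at the origin.

By (S), $D_P\mathscr A(0)$ is now the identity plus a tensor antisymmetric in $i,j$. By (F1), that tensor does not contribute to the weak formulation. Neither does the constant $\mathscr A(0)$. So we may take $\mathscr A=P+\mathscr E$, with $\mathscr E(0)=0$ and $D_P\mathscr E(0)=0$. Expanding the divergence and multiplying by $M^{-1}$ puts the system in the form $a:D^2u=b$.

Next replace $u$ by $r^{-1-\alpha/2}u(rx)$. This replaces $\mathscr E$ and $\mathscr B$ by $r^{-\alpha/2}\mathscr E$ and $r^{1-\alpha/2}\mathscr B$, evaluated at $(rx,r^{1+\alpha/2}y,r^{\alpha/2}P)$. Given $\varepsilon>0$, a small $r$ therefore yields
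$$\|j_1u\|_{C^{0,\alpha}(B_4)}\le\varepsilon,\qquad\|(\mathscr E,\mathscr B,a-I,b)\|_{C^3(B_4\times\{|J|\le2\})}\le\varepsilon.\tag{4.1}$$
In Sections 4 and 5, constants $C$ depend only on $n,k,Q,\alpha$, and $\varepsilon$ is small in terms of these.

On an open set where $u\in W^{2,2}_{\rm loc}$, every sheet satisfies
$$a(x,J_\ell):D^2u_\ell=b(x,J_\ell)\quad\text{a.e.}\tag{4.2}$$
This follows as in [L1, Lemma 3.10]. One integrates by parts, separates distinct values using $\Psi$, and notes that sheets with equal values have equal second jets a.e. Subtracting the equations of two sheets and averaging over one of them gives
$$|a(x,J_\ell):D^2w_\ell|\le C\varepsilon\rho\,(1+|D^2u|).\tag{4.3}$$

**Lemma 4.1.** *Suppose $u\in W^{2,2}_{\rm loc}(U)$, where $U\subset B_4$ is open, and let $\zeta\in W^{1,2}\cap C_c(U)$. Let $Y$ be a single-valued 1-Lipschitz map from $U$ to the jet space with $|Y|\le1$, and put $e=\max_\ell|J_\ell-Y|$. Then*
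$$\int\zeta^2|D^2u|^2\le C\int(\zeta^2+e^2|D\zeta|^2),\tag{4.4}$$
$$\int\zeta^2|a(x,Y):D^2w|^2\le C\int\big(\zeta^2\rho^2+e^2\zeta^2|D^2w|^2+e^2|D\zeta|^2\rho^2\big),\tag{4.5}$$
$$\int\zeta^2|D^2w|^2\le C\int(\zeta^2+|D\zeta|^2)\rho^2.\tag{4.6}$$

*Proof.* For a compactly supported $X\in W^{1,2}(U,\mathcal A_Q(\mathbb R^{k\times n}))$, (F1) gives
$$\int|DX|^2=\int|\operatorname{div}X|^2+\sum_{i<j}\int|D_iX_j-D_jX_i|^2.$$
Take $X_\ell=\zeta(Du_\ell-P)$, where $P$ is the matrix part of $Y$. The Hessians are symmetric, and $|\Delta u|\le C\varepsilon(1+|D^2u|)$ by (4.2). Absorbing the small term gives (4.4).

Apply (4.4) with $\zeta\rho$ in place of $\zeta$, and use $|D\rho|\le\rho+|D^2w|$. Together with (4.3), this gives (4.5).

Finally take $X=\zeta Dw$, and use (4.5) with $Y=0$. Then $e+|a(x,0)-I|\le C\varepsilon$, and absorption gives (4.6). ∎

**Proposition 4.2.** *We have $u\in W^{2,2}_{\rm loc}(\Omega)$.*

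*Proof.* We use induction on $Q$. By (F3), $u\in W^{2,2}_{\rm loc}$ off $K$; this is vacuous for $Q=1$. Normalise at a point of $K$. Let $U=B_4\setminus K$ and $d=\operatorname{dist}(\cdot,K\cap B_4)$. Fix a cutoff $\zeta\in C_c^\infty(B_4)$ equal to 1 on $B_3$.

Apply (4.4) with $Y=0$ to $\zeta(d-t)_+$, and let $t\downarrow0$. This gives $\int_U\zeta^2d^2|D^2u|^2\le C$. Since $|w|\le Cd$ and $|Dw|\le Cd^\alpha$, we get
$$\int_U\zeta^2|w|^2|D^2u|^2\le C,\qquad I(t):=\int_{\{|Dw|>t\}}\zeta^2|D^2w|^2\le Ct^{-2/\alpha}.\tag{4.7}$$
Applying (4.4) to $\zeta(|Dw|-t)_+$ gives
$$\int_{\{|Dw|>2t\}}\zeta^2|Dw|^2|D^2u|^2\le C(1+I(t)).$$
By (4.3) and (4.7), it follows that
$$\int_{\{|Dw|>2t\}}\zeta^2|\Delta w|^2\le C\varepsilon^2(1+I(t)).$$

Let $\vartheta=\min\{1,(|Dw|-2t)_+/(2t)\}$ and $X=\zeta^2\vartheta\,Dw$. Then $X$ has compact support in $U$, and
$$|DX|\le C(\zeta^2|D^2w|+\varepsilon\zeta)\mathbf 1_{\{|Dw|>2t\}}.$$
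By (F1), $\int D^2w:DX=\int\Delta w\cdot\operatorname{div}X$. On the left, the term containing $D\vartheta$ is $\zeta^2|Dw|\,D|Dw|\cdot D\vartheta\ge0$. The term containing $D\zeta$ contributes at most $C\varepsilon I(t)^{1/2}$ in absolute value. Hence
$$I(4t)\le C\varepsilon(1+I(t)).$$
Choose $\varepsilon$ so that $q:=C\varepsilon<4^{-2/\alpha}$. Iterating gives
$$I(t)\le\frac q{1-q}+q^jI(4^{-j}t),$$
and the last term tends to zero by (4.7). So $I$ is bounded.

Also $D^2w=0$ a.e. on $U\cap\{|Dw|=0\}$. Thus $j_1w$ has finite energy in $B_3\setminus K$. It is continuous and vanishes on $K$, so it belongs to $W^{1,2}(B_3)$ by the zero extension lemma [L1, Lemma 3.5].

The average solves
$$\Delta\bar u+\operatorname{div}\bar{\mathscr E}+\bar{\mathscr B}=0,\qquad\bar{\mathscr E}=\tfrac1Q\sum_\ell\mathscr E(x,J_\ell),\quad\bar{\mathscr B}=\tfrac1Q\sum_\ell\mathscr B(x,J_\ell).\tag{4.8}$$
Here $\bar{\mathscr B}$ is bounded and, with $\mathcal G$ the metric of $\mathcal A_Q$,
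$$|\bar{\mathscr E}(x)-\bar{\mathscr E}(x')|\le C\varepsilon\big(|x-x'|+|D\bar u(x)-D\bar u(x')|+\mathcal G(j_1w(x),j_1w(x'))\big).$$
The usual difference quotient argument gives $\bar u\in W^{2,2}_{\rm loc}(B_3)$. Hence $u\in W^{2,2}_{\rm loc}(B_3)$. ∎

For $x\in K$, put $a_x=a(x,\bar J(x))$.

**Corollary 4.3.** *Under (4.1), for $x\in K\cap B_1$ and $r\le1$,*
$$\int_{B_r(x)}\big(r^2\rho^2+r^4|D^2w|^2+r^{4-2\alpha}|a_x:D^2w|^2\big)\le C\int_{B_{3r/2}(x)}|w|^2.\tag{4.9}$$

*Proof.* Let $\chi$ be a standard cutoff between $B_{5r/4}(x)$ and $B_{3r/2}(x)$. By (4.6), $\|\chi^2D^2w\|_2\le Cr^{-1}\|\chi\rho\|_2$. Integration by parts then gives
$$\|\chi Dw\|_2^2\le Cr^{-1}\|w\|_{L^2(B_{3r/2}(x))}\|\chi\rho\|_2.$$
This bounds the first two terms. For the third, use (4.5) with $Y=\bar J(x)$ and a cutoff supported in $B_{5r/4}(x)$. There $e\le Cr^\alpha$ and $|a(\cdot,Y)-a_x|\le Cr$. ∎

## 5. Strong unique continuation

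We say that $w$ *vanishes to infinite order* at $x$ if $\int_{B_r(x)}|w|^2=O(r^m)$ for every $m$. Such a point lies in $K$. Put $\gamma=\alpha/2$.

For single-valued functions, estimates of the following type go back to Aronszajn–Krzywicki–Szarski and Hörmander. We give a proof that works for $Q$-valued maps.

**Lemma 5.1.** *There are $\varepsilon_1,\tau_0,C>0$ and, for each $\tau\ge\tau_0$, a positive weight $\omega=\omega(|x|)$ with*
$$\tau\le-s\omega'(s)/\omega(s)\le3\tau\qquad(0<s\le1),$$
*such that the following holds. Let $c$ be a symmetric matrix field on $B_r$, $r\le1$, with $c(0)=I$ and $\operatorname{Lip}c\le\varepsilon_1$. Then every $Q$-valued $f\in W^{2,2}$ with compact support in $B_r\setminus\{0\}$ satisfies*
$$\tau\int\omega^2|x|^\gamma(|f|^2+|x|^2|Df|^2)\le C\int\omega^2|x|^4|c:D^2f|^2.$$

*Proof.* The function $c(x)x\cdot x/|x|^2$, extended by 1 at the origin, is $C\varepsilon_1$-Lipschitz. Dividing $c$ by it, we may assume $cx\cdot x=|x|^2$.

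Use the metric $g$ with $g^{ij}=|x|^2c^{ij}$. In this proof, $\nabla$, $\Delta$ and integrals refer to $g$, whose volume form is comparable to $|x|^{-n}dx$. Put $t=-\log|x|$ and $T=\langle\nabla t,\nabla\,\cdot\,\rangle$. For $c=I$, the metric is that of a product cylinder. In general,
$$|\nabla t|=1,\qquad|\nabla^2t|\le C\varepsilon_1e^{-t},\qquad\Delta f-(n-2)Tf=|x|^2c:D^2f+O(e^{-t}|\nabla f|).$$

Set $p=\tau(2-e^{-\gamma t})$ and $q=p^2-(n-2)^2/4$. Choose $\varphi(t)$ with $\varphi'=p-(n-2)/2$, and put
$$F=e^\varphi f,\qquad Z=\Delta F-2p\,TF+qF,\qquad\mathsf E=\int e^{-\gamma t}(\tau^2|F|^2+|\nabla F|^2).$$
Since $e^\varphi(\Delta-(n-2)T)f=Z-(p'+\varphi'\Delta t)F$, we have
$$\int|Z|^2\le C\int e^{2\varphi}|x|^4|c:D^2f|^2+C\mathsf E.\tag{5.1}$$

Integration by parts, using the symmetry of the Hessians, gives
$$-\int Z\cdot TF=\int\Big(2p|TF|^2+pp'|F|^2+\nabla^2t(\nabla F,\nabla F)+\tfrac12\Delta t\,(q|F|^2-|\nabla F|^2)\Big).$$
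Here $\tau\le p\le2\tau$ and $pp'\ge\gamma\tau^2e^{-\gamma t}$. Thus
$$\tau\int|TF|^2+\gamma\tau^2\int e^{-\gamma t}|F|^2\le\tau^{-1}\int|Z|^2+C\varepsilon_1\mathsf E.$$
A second integration by parts gives
$$\int e^{-\gamma t}|\nabla F|^2=\int e^{-\gamma t}F\cdot\big(qF+(\gamma-2p)TF-Z\big),$$
and so
$$\mathsf E\le C\int\big(\tau^2e^{-\gamma t}|F|^2+|TF|^2+\tau^{-2}|Z|^2\big).$$
For small $\varepsilon_1$, these two estimates imply $\tau\mathsf E\le C\int|Z|^2$. For large $\tau$, we can absorb the last term of (5.1). The lemma follows with $\omega=e^\varphi|x|^{-n/2}$, for which $-s\omega'/\omega=p+1$. ∎

The coefficients $a(x,J_\ell)$ are multivalued and only Hölder continuous, so we cannot let $\tau\to\infty$. However, if they lie within $\eta$ of Lipschitz coefficients, we can take $\tau$ of order $1/\eta$.

**Lemma 5.2.** *Assume (4.1), and suppose $w$ vanishes to infinite order at $0$. Let $\frac12\le r\le1$ and $0<d\le\frac1{12}$. Suppose $Y$ is 1-Lipschitz on $B_r$, $Y(0)=0$, and $|J_\ell-Y|\le\eta$ on $B_r$ for all $\ell$. Then*
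$$\sup_{B_{r-2d}}\rho\le Cd^{-8}\eta^4.$$

*Proof.* We may assume $\eta>0$ is small. Put $c=a(x,Y(x))$, so that $c(0)=I$ and $\operatorname{Lip}c\le C\varepsilon$. Since $e\le\min\{\eta,C|x|^\alpha\}$, we have $e^2\le C\eta|x|^{2\gamma}$.

Let $\chi$ be a standard cutoff between $B_{r-d}$ and $B_r$, and put $\zeta=\chi\omega|x|^2$. By (4.9), $\rho$ and $D^2w$ also vanish to infinite order at $0$. By cutting off near $0$ and passing to the limit, we may therefore use this singular weight in Lemma 4.1, and take $f=\chi w$ in Lemma 5.1.

Apply (4.5), and then (4.6) with $|x|^\gamma\zeta$ in place of $\zeta$. This gives
$$\int\zeta^2|c:D^2w|^2\le C\int\Big(\zeta^2+\eta|x|^{2\gamma}\big(|x|^{-2}\zeta^2+|D\zeta|^2\big)\Big)\rho^2.$$
Let $\mathsf X=\int_{B_{r-d}}\omega^2|x|^{2+\gamma}\rho^2$, which is finite. On $B_{r-d}$ we have $|D\zeta|\le C\tau\omega|x|$. On the remaining annulus, $\rho\le1$ and $\omega\le\omega(r-d)$. So Lemma 5.1 yields
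$$\tau\mathsf X\le C_1(1+\eta\tau^2)\big(\mathsf X+d^{-4}\omega(r-d)^2\big).$$
Choose $\tau=1/(4C_1\eta)$. For small $\eta$, we have $\tau\ge\tau_0$ and $C_1(1+\eta\tau^2)\le\tau/2$. Hence $\mathsf X\le d^{-4}\omega(r-d)^2$.

The function $\omega(s)^2s^{2+\gamma}$ is decreasing, and $\omega(r-2d)\ge e^{\tau d}\omega(r-d)$. Thus
$$\int_{B_{r-2d}}\rho^2\le Cd^{-4}e^{-2\tau d}.$$
Since $\|\rho\|_{C^{0,\alpha}}\le1$, we have $\sup\rho\le C(\int\rho^2)^{\alpha/(n+2\alpha)}$ on this ball. Therefore $\sup_{B_{r-2d}}\rho\le Cd^{-4}e^{-d/(C\eta)}\le Cd^{-8}\eta^4$. ∎

**Proposition 5.3.** *Under (4.1), if $w$ vanishes to infinite order at $0$, then $w\equiv Q[\![0]\!]$ on $B_{1/2}$.*

*Proof.* **Step 1: classical comparison solutions.** Suppose $\rho\le\delta\le\varepsilon$ on $B_r$, where $\frac12\le r\le1$. We claim that there is a single-valued solution $h$ of the system on $B_r$ with
$$\|h-\bar u\|_{C^{1,\gamma}(B_r)}\le C\delta^{1/2},\qquad\|h\|_{C^{2,\gamma}(B_{r-d})}\le Cd^{-3}\quad(0<d<r).\tag{5.2}$$
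By (4.8), $h=\bar u+\phi$ is a solution if
$$-\Delta\phi=\operatorname{div}\big[\mathscr E(x,\bar J+j_1\phi)-\bar{\mathscr E}\big]+\big[\mathscr B(x,\bar J+j_1\phi)-\bar{\mathscr B}\big],\qquad\phi|_{\partial B_r}=0.$$
At $\phi=0$, the brackets are $O(\delta)$ in $C^0$ and bounded in $C^{0,\alpha}$. They are therefore $O(\delta^{1/2})$ in $C^{0,\gamma}$. By (4.1), they define $C\varepsilon$-Lipschitz maps from the unit ball of $C^{1,\gamma}$ to $C^{0,\gamma}$.

The global $C^{1,\gamma}$ theory for the Laplacian [GT, Theorems 8.33–8.34] and the contraction principle now give $h$ and the first bound. By difference quotients, $h\in W^{2,2}_{\rm loc}$. Thus $a(x,j_1h):D^2h=b(x,j_1h)$, with $C^{0,\gamma}$ coefficients. Interior Schauder theory gives the second bound.

**Step 2: iteration.** Set
$$r_j=\tfrac12+2^{-j-1},\quad d_j=2^{-j}/12,\quad\kappa=\frac\gamma{2+2\gamma},\quad L=16^{1/\kappa},\quad\delta_j=\varepsilon L^{-j}.$$
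Then $r_{j+1}=r_j-3d_j$ and $L\ge2^8$. We show by induction that $\rho\le\delta_j$ on $B_{r_j}$. For $j=0$ this follows from (4.1).

Assume it holds up to $j$. Let $h_0,\dots,h_j$ be the corresponding solutions from Step 1, and put $h_{-1}=0$. Interpolating between $C^1$ and $C^{2,\gamma}$ in (5.2), we obtain
$$\|h_i-h_{i-1}\|_{C^2(B_{r_i-d_i})}\le Cd_i^{-3}\delta_i^\kappa\le C\varepsilon^\kappa2^{-i}\qquad(0\le i\le j).$$
Summing over $i$ shows that $Y=j_1h_j-j_1h_j(0)$ is 1-Lipschitz on $B_{r_j-d_j}$, provided $\varepsilon$ is small. Also $|J_\ell-Y|\le C\delta_j^{1/2}$ there, because $\bar J(0)=0$. Lemma 5.2 gives
$$\sup_{B_{r_{j+1}}}\rho\le C2^{8j}\delta_j^2\le C\varepsilon\delta_j\le\delta_{j+1}.$$
This completes the induction. Letting $j\to\infty$ proves the proposition. ∎

## 6. Frequency

Assume (4.1), and suppose that $w$ does **not** vanish to infinite order at $0$. Constants may now depend on $u$.

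For $x\in K\cap B_1$, let $U_r(x)=x+a_x^{1/2}B_r$. For small $\varepsilon$, we have $B_{0.9r}(x)\subset U_r(x)\subset B_{1.1r}(x)$. Put $R_xw(z)=(z-x)\cdot Dw(z)$ and
$$H(x,r)=r^{-n}\int_{U_r(x)}|w|^2,\qquad N(x,r)=\frac{\int_{U_r(x)}w\cdot R_xw}{\int_{U_r(x)}|w|^2}=\frac{r\,\partial_rH}{2H}.$$
This is a solid-integral version of Almgren's frequency.

**Lemma 6.1.** *If $r\le1/2$ and $H(x,r)>0$, then*
$$r\,\partial_rN\ge\frac{2\int_{U_r(x)}|R_xw-Nw|^2}{\int_{U_r(x)}|w|^2}-Cr^\alpha\frac{H(x,2r)}{H(x,r)}.$$

*Proof.* Change variables affinely so that $x=0$ and $a_x=I$. Write $R=R_0$ and $\chi=(r^2-|z|^2)/2$. All integrals are over $B_r$. Let $\mathsf h=\int|w|^2$ and $\mathsf I=\int w\cdot Rw$. Then
$$r\mathsf h'-n\mathsf h=2\mathsf I,\qquad\mathsf I=\int\chi(|Dw|^2+w\cdot\Delta w).$$
The divergence theorem for the field $\chi(|Dw|^2z-2Rw\cdot Dw)$ gives
$$\int(r^2-n\chi)|Dw|^2=2\int|Rw|^2-2\int\chi\,Rw\cdot\Delta w.$$
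Hence
$$r\mathsf I'-n\mathsf I=2\int|Rw|^2+\int\big((r^2-n\chi)w-2\chi Rw\big)\cdot\Delta w.$$
By (4.9), the last integral is at most $Cr^\alpha\mathsf h(2r)$ in absolute value. Differentiating $N=\mathsf I/\mathsf h$ proves the claim. ∎

**Lemma 6.2.** *There are $r_0,\Lambda>0$ such that the following hold for $x\in K_0:=K\cap\overline B_{r_0}$ and $0<r\le8r_0$.*

1. *$0<H(x,2r)\le\Lambda H(x,r)$.*
2. *The function $\hat N(x,r)=N(x,r)+\Lambda r^\alpha$ is nondecreasing in $r$, and $1+\alpha\le\hat N\le\Lambda$.*
3. *For $r\le r_0$, put $W(x,r)=\hat N(x,8r)-\hat N(x,4r)$. There is $r'\in[4r,8r]$ with*
$$\int_{B_{3r}(x)}|R_xw-N(x,r')w|^2\le C\,W(x,r)\,r^nH(x,r).\tag{6.1}$$

*Proof.* Since the vanishing order at $0$ is finite,
$$\liminf_{r\to0}\frac{\int_{B_{40r}}|w|^2}{\int_{B_r}|w|^2}<\infty.$$
So there are $\Gamma>1$ and arbitrarily small $r_0$ such that $0<H(x,s)\le\Gamma H(x,s')$ for all $x\in K_0$ and $s,s'\in[4r_0,32r_0]$. For each $x\in K_0$, the mean value theorem gives $s\in[8r_0,16r_0]$ with $N(x,s)\le\log\Gamma$.

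Let $\Gamma'=\Gamma+4^{1+\log\Gamma}$. Let $(r_*,s]$ be the maximal interval on which $H(x,2r)<2\Gamma'H(x,r)$. It contains $[4r_0,s]$. If $r_0$ is small in terms of $\Gamma$, Lemma 6.1 gives $N\le1+\log\Gamma$ on this interval. Integrating $r\partial_r\log H=2N$ shows that in fact $H(x,2r)\le\Gamma'H(x,r)$ there. By continuity, $r_*=0$. This proves (1).

Take $\Lambda$ large in terms of $\Gamma$, and $r_0$ small. Lemma 6.1 then gives the upper bound in (2), and
$$r\,\partial_r\hat N\ge\frac{2\int_{U_r(x)}|R_xw-Nw|^2}{\int_{U_r(x)}|w|^2}.$$
This proves monotonicity, and integrating over $[4r,8r]$ gives (3). Finally, $H(x,r)\le Cr^{2+2\alpha}$ because $x\in K$. This forces $\hat N(x,0+)\ge1+\alpha$. ∎

**Blow-ups.** Let $x_j\in K_0$ and $r_j\to0$. By (4.9) and Lemma 6.2(1), the maps
$$w_j(z)=H(x_j,r_j)^{-1/2}\,w(x_j+r_jz)$$
are bounded in $W^{2,2}$ on every ball, and $a_{x_j}:D^2w_j\to0$ in $L^2_{\rm loc}$. By (F4), after passing to a subsequence, $a_{x_j}\to a_\infty$ and $j_1w_j\to j_1v$ in $L^2_{\rm loc}$, for some $v\in W^{2,2}_{\rm loc}(\mathbb R^n)$.

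The limit is outer stationary for the constant coefficients $a_\infty$. By (F2) and a linear change of variables, $a_\infty:D^2v_\ell=0$ a.e. Call $y$ a *marked point* if $y=\lim(y_j-x_j)/r_j$ for some $y_j\in K_0$. The origin is marked.

**Lemma 6.3.** *Let $y$ be a marked point. There are no smooth vector fields $X_1,\dots,X_{n-1}$, linearly independent at $y$, and constants $c_i$, such that $X_i\cdot Dv_\ell=c_iv_\ell$ a.e. near $y$ for all $i$ and $\ell$.*

*Proof.* By Lemma 6.2(1), $H(y_j,r_j)$ and $H(x_j,r_j)$ are comparable. Apply Lemma 6.2(2) and (4.9) at $y_j$, and pass to the limit. For small $s$, this gives
$$\int_{B_s(y)}|v|^2\ge C^{-1}s^{n+2\Lambda},\qquad\int_{B_s(y)}|j_1v|^2\le Cs^{n+2\alpha}.\tag{6.2}$$

Suppose the fields exist. Differentiating the relations gives $|D^2v_\ell(X_i,\cdot)|\le C|j_1v|$ near $y$. The equation $a_\infty:D^2v_\ell=0$ controls the one remaining second derivative. Thus $f=|j_1v|\in W^{1,2}$ satisfies $|Df|\le Cf$ in a ball about $y$.

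The functions $\log(f+t)$, $t>0$, are then uniformly Lipschitz on that ball. So $f$ either vanishes identically there or has a positive lower bound. Both alternatives contradict (6.2). ∎

## 7. Proof of Theorem B

We keep the assumptions of Section 6 until the final subsection.

**The case $n=2$.** The origin is isolated in $K$. Otherwise, choose $y_j\in K_0\setminus\{0\}$ tending to $0$, and blow up at $0$ with $r_j=|y_j|$. Since $W(0,r_j)\to0$, (6.1) gives $R_0v=\hat N(0,0+)v$ in $B_3$. This contradicts Lemma 6.3 at a marked point on the unit circle.

From now on let $n\ge3$.

**Lemma 7.1.** *There are $r_1,C>0$ such that every finite measure $\mu$ on $K_0$ satisfies*
$$\beta_\mu(x,r)^2\le Cr^{2-n}\int_{B_r(x)}W(y,r)\,d\mu(y)\qquad(x\in K_0,\ r\le r_1).$$

*Proof.* Rescale so that $x=0$, $r=1$ and $H(0,1)=1$. Fix a measurable labelling of the sheets. Let $\Pi$ be the orthogonal projection onto $w^\perp$ in $L^2(B_2,(\mathbb R^k)^Q)$, and consider the quadratic form
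$$q(\xi)=\|\Pi(\xi\cdot Dw)\|^2,\qquad\xi\in\mathbb R^n.$$
If $r_1$ is small, its two largest eigenvalues have a uniform positive lower bound. Otherwise, a blow-up would satisfy $\xi_i\cdot Dv=c_iv$ in $B_2$ for $n-1$ orthonormal vectors $\xi_i$. This contradicts Lemma 6.3 at the origin.

For $y\in K_0\cap B_1$, (6.1) and Lemma 6.2(1) give
$$\|\Pi(R_0w)-\Pi(y\cdot Dw)\|^2\le CW(y,1).$$
Assume $\mu(B_1)>0$, and let $\bar y$ be the barycentre of $\mu$ on $B_1$. Since the mean minimises the mean square deviation,
$$\int_{B_1}q(y-\bar y)\,d\mu\le C\int_{B_1}W(y,1)\,d\mu.$$
Now take $V$ through $\bar y$, parallel to the eigenvectors of the $n-2$ smallest eigenvalues of $q$. ∎

**Lemma 7.2.** *Given $\theta,\eta>0$, there are $\delta,r_2>0$ with the following property. If $x\in K_0$, $r\le r_2$, $E\le\Lambda$ and $\hat N(x,r)\le E-\eta$, then the set*
$$\{z\in K_0\cap B_{5r}(x):E-\delta\le\hat N(z,r)\le\hat N(z,100r)\le E\}$$
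*lies within distance $\theta r$ of an affine $(n-3)$-plane.*

*Proof.* Otherwise there are counterexamples with $\delta_j,r_j\to0$ and $E_j\to E$. In each, choose $n-1$ points of the set, each at distance at least $\theta r_j$ from the affine span of its predecessors. Blow up at $x_j$. The chosen points converge to affinely independent points $z^1,\dots,z^{n-1}$. By (6.1) at scale $10r_j$,
$$R_{z^i}v=Ev\quad\text{in }B_2\text{ for every }i.$$

By Lemma 6.3 at the origin, the vectors $z^i$ are linearly dependent. Since they are affinely independent, $0$ is an affine combination of them. Therefore $R_0v=Ev$ in $B_2$, and so $N(x_j,r_j)\to E$. This contradicts $\hat N(x_j,r_j)\le E_j-\eta$. ∎

**Lemma 7.3.** *There is $\eta>0$ such that the following holds for all sufficiently small $R$. Let $B_{s_i}(x_i)$ be finitely many disjoint balls with $x_i\in K_0\cap B_R(x)$ and $s_i\le R$. If $\hat N(x_i,100R)-\hat N(x_i,s_i)\le\eta$ for all $i$, then $\sum s_i^{n-2}\le C_0(n)R^{n-2}$.*

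*Proof.* Put $\mu_t=\sum_{s_i\le t}s_i^{n-2}\delta_{x_i}$. We show that $\mu_t(B_t(y))\le C_0t^{n-2}$ for all $y$ and all $t\le R$. This is trivial for $t<\min s_i$.

Suppose it holds at all scales up to $t/2$. Then
$$\mu_s(B_{2s}(y))\le C(n)s^{n-2}\qquad\text{for all }y\text{ and all }s\le2t.$$
Indeed, the hypothesis and a covering control $\mu_{s/4}$, while disjointness bounds the number of balls with $s/4<s_i\le s$.

Let $\mu$ be the restriction of $\mu_t$ to $B_t(y)$. If $\beta_\mu(x_j,s)\ne0$, then $B_s(x_j)$ contains a second centre. By disjointness, every centre in $B_s(x_j)$ then has radius at most $s$. So for $r\le2t$, Lemma 7.1 and Fubini's theorem give
$$\int_{B_r(z)}\int_0^r\beta_\mu^2\,\frac{ds}s\,d\mu\le C\sum_{x_i\in B_{2r}(z),\ s_i\le r}s_i^{n-2}\int_{s_i}^rW(x_i,s)\frac{ds}s\le C\eta r^{n-2}.$$
For small $\eta$, (F5) gives the claim at scale $t$. ∎

### The covering estimate

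Fix $\eta$ from Lemma 7.3. Let $\theta=\theta(n)\le1/100$ be chosen below, and take $\delta$ from Lemma 7.2. Let $R_0$ be small enough for Lemmas 7.1–7.3 to apply at all scales up to $R_0$.

Fix $0<s<R_0$. For $E\le\Lambda$, let $\mathcal C(E)$ be the least constant with the following property. Whenever $\theta s\le R\le R_0$, the set $F\subset K_0$ lies in a ball of radius $R$, and $\hat N(\cdot,100R)\le E$ on $F$, the set $F$ can be covered by at most $\mathcal C(E)(R/s)^{n-2}$ balls of radius $5s$. Clearly $\mathcal C(E)<\infty$, and $\mathcal C(E)=0$ for $E<1$. We bound $\mathcal C(\Lambda)$ independently of $s$.

Take such a set $F$. If $R\le s$, one ball suffices. Otherwise, for $z\in F$ let $s_z$ be the least $r\in[s,R]$ with $\hat N(z,r)\ge E-\eta$, and put $s_z=R$ if there is none. Vitali's lemma gives finitely many disjoint balls $B_{s_i}(x_i)$, with $s_i=s_{x_i}$, whose fivefold enlargements cover $F$. At most $C(n)$ of them have $s_i=R$, and Lemma 7.3 applies to the others. Thus
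$$\sum_is_i^{n-2}\le C_1(n)R^{n-2}.$$

If $s_i=s$, we keep the ball $B_{5s}(x_i)$. If $s_i>s$, then $\hat N(x_i,s_i)\le E-\eta$ by continuity. In this case we divide $F\cap B_{5s_i}(x_i)$ into two parts.

- The points with $\hat N(z,s_i)\ge E-\delta$ are covered by $C_2(n)\theta^{3-n}$ balls of radius $\theta s_i$, by Lemma 7.2.
- The other points satisfy $\hat N(z,100\theta s_i)\le E-\delta$. They are covered by $C_2(n)\theta^{-n}$ balls of radius $\theta s_i$.

Applying the definition of $\mathcal C$ in these smaller balls gives
$$\mathcal C(E)\le\theta^{2-n}+C_1\big(1+C_2\theta\,\mathcal C(E)+C_2\theta^{-2}\mathcal C(E-\delta)\big).$$
Choose $\theta$ with $C_1C_2\theta\le1/2$. Then $\mathcal C(E)\le C(n)(1+\mathcal C(E-\delta))$. After at most $\lceil\Lambda/\delta\rceil$ steps, we obtain a bound for $\mathcal C(\Lambda)$ that is independent of $s$. Consequently, for $s,R<R_0$ and all $x$,
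$$|\{\operatorname{dist}(\cdot,K_0)<s\}|\le Cs^2,\qquad\mathcal H^{n-2}(K_0\cap B_R(x))\le CR^{n-2}.\tag{7.1}$$

Let $\mu$ be the restriction of $\mathcal H^{n-2}$ to $K_0$. Lemma 7.1, (7.1) and Fubini's theorem give
$$\int\int_0^{R_0}\beta_\mu(x,r)^2\frac{dr}r\,d\mu(x)\le C\int\int_0^{R_0}W(y,r)\frac{dr}r\,d\mu(y)\le C\Lambda\,\mu(K_0)<\infty.$$
By (F6), $K_0$ is countably $(n-2)$-rectifiable.

### Conclusion

Return to the original map on $\Omega$. It belongs to $W^{2,2}_{\rm loc}$ by Proposition 4.2.

Let $Z\subset K_u$ be the set where $w$ vanishes to infinite order. It is open by Proposition 5.3. Its complement is also open, because $K_u$ is closed and Lemma 6.2(1) applies near every point of $K_u\setminus Z$. Since $\Omega$ is connected, either $K_u=\Omega$ or $Z=\varnothing$. In the second case, the results of this section apply near every point of $K_u$. This proves (1).

We prove (2) by induction on $Q$. If $K_u=\Omega$, and in particular if $Q=1$, then $\mathcal B_u=\varnothing$. Otherwise, (1) controls $K_u$. By (F3), $\Omega\setminus K_u$ is covered by countably many balls on which $u$ is a sum of solutions of smaller multiplicity. On each ball, $\mathcal B_u$ lies in the union of the branch sets of these solutions.

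Thus $\mathcal B_u$ is contained in a countable union of compact, countably $(n-2)$-rectifiable sets of finite $\mathcal H^{n-2}$ measure. Each of these has zero 2-capacity: see [EG, §4.7] for $n\ge3$, while for $n=2$ they are finite sets. Capacity is countably subadditive, so $\mathcal B_u$ has zero 2-capacity.

Finally, if $Q=2$, then $\mathcal B_u\subset K_u$ by (F3), and local finiteness follows from (1). ∎
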